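\documentclass[12pt]{article}
\usepackage{amsthm,amsfonts,amsmath,amssymb}

\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}

\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\g{\mathfrak{sl}_2}
\def\gh{\widehat{\mathfrak{sl}_2}}
\def\Om{\Omega}
\def\eps{\varepsilon}
\def\bH{{\mathbf H}}
\def\bP{{\mathbf P}}
\def\sL{{\mathsf L}}
\def\cL{{\cal L}}
\def\X{{\cal X}}
\def\K{{\cal K}}
\def\D{{\cal D}}
\def\E{{\cal E}}
\def\T{{\cal T}}
\def\cS{{\cal S}}
\def\V{{\cal V}}
\def\MM{{\mathbb M}}
\def\up{^{\uparrow}}
\def\dn{^{\downarrow}}
\def\tr{\operatorname{tr}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\beq{\begin{equation}}
\def\eeq{\end{equation}}

\title{Tensor powers of $\mathfrak{sl}_2$-modules and the vacuum representations of $\widehat{\mathfrak{sl}_2}$ of arbitrary level: the scaling limit of the Takhtajan--Babujian chain}
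\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove, for every $k$, that the spin density of the integrable antiferromagnetic chain of spin $k/2$ converges in the vacuum sector to two commuting affine Lie algebras $\gh$ of level $k$, as predicted by Affleck. The rescaled Hamiltonian converges there to $L_0+\bar L_0$, and the finite-size correction to the ground state energy gives the central charge $3k/(k+2)$. The proof does not use Bethe roots or the string hypothesis.
\end{abstract}

\section{Introduction. Schur--Weyl modules, spin chains, and the vacuum representations of $\gh$}

Let $V_j$ be the irreducible $\g$-module of dimension $j+1$. Tsilevich and Vershik \cite{TV} identified the basic representation $L_{0,1}$ of $\gh$, as a graded $\g$-module, with an inductive limit of the Schur--Weyl modules $V_1^{\otimes N}$. The algebraic fact behind their theorem holds at every level: the vacuum module $L_{0,k}$ is a limit of fusion powers of $V_k$, see \cite{FL,FF}. But a fusion power is only the associated graded space of a tensor power. So this fact does not tell us whether the affine algebra, with its central extension and its inner product, can be found in the tensor powers themselves, on which the loop algebra acts with level zero.

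Physics suggests where to look. One of the motivations of infinite-dimensional Schur--Weyl duality \cite{SW} was the antiferromagnetic limit of the Coxeter--Laplace operator, i.e., of the Heisenberg Hamiltonian on $V_1^{\otimes N}$. Its integrable analog on $V_k^{\otimes N}$ is the Hamiltonian of Takhtajan \cite{Tak} and Babujian \cite{Bab}. In 1986 Affleck \cite{Aff} (see also \cite{AH}) predicted that near the ground state this chain is described by the $SU(2)$ Wess--Zumino--Witten model of level $k$. In particular, the loop algebra should split into a left and a right affine algebra whose central terms cancel.

{\it We prove this prediction for the current algebra, for all $k$. We construct explicit, asymptotically isometric maps $L_{0,k}\otimes L_{0,k}\to V_k^{\otimes N}$ under which the Fourier modes of the spins become the affine currents and the Hamiltonian becomes the grading.}

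The evidence for the prediction comes from Bethe ansatz computations, which rest on the string hypothesis or on assumptions about the zeros of eigenvalues \cite{Tak,Bab,KR,Suz}, and from numerical work such as \cite{BDFI}. Rigorous limits of lattice current and Virasoro algebras are known for free fermions \cite{ZW,OS}. For spin $1/2$ there is a rigorous theory of the Bethe roots \cite{Koz}, and the height function of the corresponding six-vertex model has recently been shown to converge to the Gaussian free field \cite{DKLM,ADHLM}. For $k\ge2$ the Bethe roots of the ground state are not real, and the expected limit has central charge $3k/(k+2)>1$. We know of no earlier rigorous result on the scaling limit in this case.

We work with the commuting transfer matrices and their functional relations, the $T$-system \cite{KR,KP,KNS}. It is a familiar idea in physics that the two chiral halves of the limit theory appear when the spectral parameter is near $\pm\pi^{-1}\log N$, see \cite{KP,BLZ}. Our key observation is that the Yang--Baxter equation makes the monodromy matrices in these two windows commute {\it in norm}, up to $O(1/\log N)$, and that this estimate is the wave equation for the spin density. The level is then read off from a conserved Wronskian of the linearized $T$-system. The latter computation is a variant of the dilogarithm method of \cite{KP}.

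Section~\ref{sec:main} contains the definitions and the statement of Theorem~\ref{main}, and Sec.~\ref{sec:proof} contains its proof. In Sec.~\ref{sec:more} we compute the central charge, pass to the loop group and the Virasoro algebra, and give examples.

\smallskip
{\it Throughout, $k\ge1$ is fixed and $N$ is even.}

\section{The main theorem}\label{sec:main}

\subsection{The chain, its chiral modes, and the statement of the theorem}

Let $\X_N=V_k^{\otimes N}$, with its standard inner product (linear in the second argument). Let $P_J$ be the projection of $V_k\otimes V_k$ onto $V_{2J}$. The Takhtajan--Babujian Hamiltonian is
$$
H=\sum_{n\in\Z/N}h_{n,n+1},\qquad h=\sum_{J=1}^k\Bigl(1+\frac12+\dots+\frac1J\Bigr)P_J .
$$
Its lowest eigenvalue $E_N$ is simple, and the unit eigenvector $\Om_N$ is $\g$-invariant (Lemma~\ref{PF}). Write $x^{(n)}$ for the action of $x\in\g$ on the $n$th factor, and let $\mathsf S$ be the cyclic permutation of the factors with $\mathsf Sx^{(n)}\mathsf S^{-1}=x^{(n-1)}$. The rescaled energy $\bH$ and the momentum $\bP$ are defined by
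$$
\bH=\frac N{\pi^2}(H-E_N),\qquad i^{kN}\mathsf S=e^{-2\pi i\bP/N},\quad -\frac N2<\bP\le\frac N2 .
$$
The operators
$$
J_m(x)=\sum_{n=1}^Ne^{2\pi imn/N}x^{(n)},\qquad x\in\g,\ m\in\Z,
$$
satisfy $[J_m(x),J_n(y)]=J_{m+n}([x,y])$. Fix a smooth function $\chi$ with support in $(-1,1)$ and $\chi(0)=1$.

\begin{definition}
For $m\ne0$, the chiral mode $x^\pm_{m,N}$ is obtained from $J_{\pm m}(x)$ by multiplying its block from the eigenspace $\bH=b$ to the eigenspace $\bH=a$ by $\chi(a-b+m)$.
\end{definition}

On the other side, let $\V=L_{0,k}\otimes L_{0,k}$ be the algebraic tensor product of two irreducible unitary vacuum modules, with vacuum vector $\Om$. The two copies of $\gh$ act by operators $x^\pm_m$ with
$$
[x^\pm_m,y^\pm_n]=[x,y]^\pm_{m+n}+mk\,\delta_{m+n,0}\,(x,y),\qquad (x,y)=\tr_{\C^2}xy .
$$
Let $L_0^\pm$ be the two degree operators. The tensor algebra on the symbols $x^\pm_m$, $m<0$, maps onto $\V$. Choose a bigraded $\g$-equivariant linear section of this map. In the resulting expression for $v\in\V$, replace each $x_m^\pm$ by $x^\pm_{m,N}$ and $\Om$ by $\Om_N$. This defines $\g$-equivariant maps
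$$
\Theta_N:\V\to\X_N,\qquad\Theta_N\Om=\Om_N .
$$

\begin{theorem}\label{main}
For all $v,w\in\V$, $x\in\g$, and $m\in\Z$, as $N\to\infty$,
\begin{gather*}
\langle\Theta_Nv,\Theta_Nw\rangle\to\langle v,w\rangle,\\
\|J_m(x)\Theta_Nv-\Theta_N(x^+_m+x^-_{-m})v\|\to0,\\
\|\bH\Theta_Nv-\Theta_N(L_0^++L_0^-)v\|\to0,\qquad
\|\bP\Theta_Nv-\Theta_N(L_0^+-L_0^-)v\|\to0 .
\end{gather*}
\end{theorem}

\smallskip\noindent{\bf Remarks. 1.} The proof shows that another choice of $\chi$ or of the section changes $\Theta_Nv$ by $o(1)$. So the identification is canonical in the limit.

\medskip\noindent{\bf 2.} The theorem describes the sector generated by the currents from the ground state. The chain is also expected to have low-energy sectors corresponding to the other integrable modules of level $k$. We do not construct them, and we do not claim to describe the whole low-energy spectrum.

\section{Proof of the main theorem}\label{sec:proof}

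Constants may depend on $k$ and on the indices that are kept fixed. They do not depend on $N$ unless this is indicated. We denote by $\sigma^a=2S^a\in\g$, $a=1,2,3$, the Pauli matrices, acting in any $V_j$.

\smallskip\noindent{\bf 1. Transfer matrices.} Put $f\up(u)=f(u+i/2)$ and $f\dn(u)=f(u-i/2)$. Let $\Sigma=\{|\Im u|\le1/2\}$ and $s(u)=1/(2\cosh\pi u)$, so that $\int_\R s=1/2$. For a bounded holomorphic function $f$ on $\Sigma$, the Poisson formula gives
\beq\label{poisson}
f=s*(f\up+f\dn),\qquad\log|f|\le s*\log|f\up f\dn|\qquad\text{on }\R .
\eeq

Let $R_{jl}(u)$ act on the component $V_{j+l-2r}$ of $V_j\otimes V_l$ by the scalar
$$
\prod_{0\le a<r}(u-ic_a)\prod_{r\le a<\min(j,l)}(u+ic_a),\qquad c_a=\frac{j+l}2-a .
$$
Taking $l=k$, put $\sL_j(u)=R_{jk}(u-i/2)$ and $q_j(u)=\prod_{a<\min(j,k)}(u^2+c_a^2)$. Then $\sL_j\up/\sqrt{q_j}$ is unitary on $\R$. We regard $\sL_j$ as a matrix in the auxiliary space $V_j$ whose entries are operators in $V_k$. Put $\omega_k(u)=u$ and $\omega_j=1$ for $j\ne k$. We use three standard algebraic facts \cite{KRS,KR,CP}.

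\begin{itemize}
\item[(R1)] $R_{jl}(u-v)\sL_j(u)\sL_l(v)=\sL_l(v)\sL_j(u)R_{jl}(u-v)$.
\item[(R2)] $\sL_j(\bar u)^*=\sL_j(u)^\natural$, where $\natural$ is the antiautomorphism of $\operatorname{End}V_j$ that sends $x\in\g$ to $-x$.
\item[(R3)] In the auxiliary space $V_j\otimes V_j$, the product $\sL_j\up\sL_j\dn$ preserves the $\g$-invariant line and acts on it by $q_j$. On the quotient it acts by $\omega_j\sL_{j-1}\sL_{j+1}$, under a constant $\g$-isomorphism with $V_{j-1}\otimes V_{j+1}$.
\end{itemize}

We normalize $\sL_j$ by the even function
$$
\varkappa_j(u)=\prod_{a<\min(j,k)}\ 2\prod_\pm\frac{\Gamma\bigl(\frac12(c_a+\frac32\pm iu)\bigr)}{\Gamma\bigl(\frac12(c_a+\frac12\pm iu)\bigr)} .
$$
It satisfies $\varkappa_j\up\varkappa_j\dn=q_j$. For $|\Im u|\le1$ it is holomorphic and comparable with $(|u|+j)^{\min(j,k)}$, uniformly in $j$. The function $\omega_j\varkappa_{j-1}\varkappa_{j+1}/q_j$ is bounded in $\Sigma$, has modulus one on the boundary, and tends to $1$ at $+\infty$ and to $\pm1$ at $-\infty$. Considering its zeros, we see that it equals $1$ for $j\ne k$ and $\tanh(\pi u/2)$ for $j=k$. Put
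$$
\cL_j=\sL_j/\varkappa_j,\qquad M_j=\cL_j^{(1)}\cdots\cL_j^{(N)},\qquad\tau_j(u;\phi)=\tr_{V_j}e^{i\phi\sigma^3}M_j(u),
$$
and $\tau_j(u)=\tau_j(u;0)$. For fixed real $\phi$, these operators commute, are self-adjoint for real $u$, and satisfy $\tau_0=1$ and
\beq\label{T}
\tau_j\up\tau_j\dn=1+w_j\tau_{j-1}\tau_{j+1},\qquad w_k=\tanh^N\frac{\pi u}2,\quad w_j=1\ \ (j\ne k).
\eeq
Since $\cL_k(i/2)$ is $i^k$ times the transposition of the two factors, we have
\beq\label{ham}
\tau_k(i/2)=e^{-2\pi i\bP/N},\qquad\tau_k(i/2)^{-1}\tau_k'(i/2)=-2i(H-Ne_k),
\eeq
where
$$
e_k=\sum_{a=1}^k\frac1a-\frac12\Bigl(\frac{\Gamma'}\Gamma\Bigl(\frac{k+1}2\Bigr)-\frac{\Gamma'}\Gamma\Bigl(\frac12\Bigr)\Bigr).
$$
For real $\phi\ne0$, the operator $\tau_k(i/2;\phi)$ is still unitary, and the second formula in~\eqref{ham} defines the Hamiltonian $H(\phi)$ with twisted boundary conditions.

On the upper boundary of $\Sigma$ the matrix $\cL_j$ is unitary. On the lower one $\cL_j^\natural$ is unitary, and $\natural$ preserves the trace. Hence, by the Phragm\'en--Lindel\"of principle,
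\beq\label{bound}
\|\tr X_0\cL_j^{(1)}(u)X_1\cdots\cL_j^{(n)}(u)X_n\|\le(j+1)\prod\|X_r\|,\qquad u\in\Sigma,
\eeq
for every $n$ and all $X_r\in\operatorname{End}V_j$. In particular, all products $\cL_j^{(1)}\cdots\cL_j^{(n)}$ are uniformly bounded in $\Sigma$.

Let $\tau^x_{j,n}$ be the trace $\tau_j$ with $x\in\g$ inserted after the $n$th factor. The $\g$-invariance of $\cL_j$ gives $[x^{(n)},\tau_j]=\tau^x_{j,n}-\tau^x_{j,n-1}$. Thus
\beq\label{ward}
[J_m(x),\tau_j]=(1-e^{2\pi im/N})\sum_{n=1}^Ne^{2\pi imn/N}\tau^x_{j,n},
\eeq
and this commutator is bounded uniformly in $N$. Finally, $R_{jl}(u)$ is proportional to $1+O(1/u)$. Applying (R1) to the monodromy matrices that start at the site $n+1$, we get
\beq\label{key}
\|[\tau^x_{j,n}(u),\tau_l(v)]\|\le\frac{C}{|u-v|},\qquad u,v\in\R .
\eeq

\smallskip\noindent{\bf 2. The ground state.} We begin with the argument of Lieb and Mattis \cite{LM}.

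\begin{lemma}\label{PF}
The lowest eigenvalue of $H$ is simple, and its eigenvector is invariant.
\end{lemma}
\begin{proof}
For an operator $X$ in $V_k\otimes V_k$, put ${\cal C}X=\sum_a[S^a\otimes1,[S^a\otimes1,X]]$. If $X=\sum f_JP_J$, then, by the Clebsch--Gordan formulas, ${\cal C}X$ acts on $V_{2J}$ by
$$
\frac{(J+1)\bigl((k+1)^2-(J+1)^2\bigr)(f_J-f_{J+1})+J\bigl((k+1)^2-J^2\bigr)(f_J-f_{J-1})}{2(2J+1)} .
$$
Hence ${\cal C}h=\frac12(1-(k+1)^2P_0)$, and
$$
h={\rm const}+\tfrac12\int_0^\infty\bigl(1-(k+1)^2e^{-t\cal C}P_0\bigr)\,dt .
$$
Use the standard weight basis, with the signs of its vectors alternated at every second site. Then $P_0$ has nonnegative entries. The semigroup $e^{-t\cal C}$ preserves this property, since the off-diagonal part of $-\cal C$ is $X\mapsto S^+XS^-+S^-XS^+$. So the off-diagonal entries of $h$ are nonpositive, and those that transfer one unit of spin are negative.

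By the Perron--Frobenius theorem, $H$ has a unique ground state of weight zero. It is not orthogonal to the product of two-site singlets, so it is invariant. Every irreducible submodule of $\X_N$ contains a vector of weight zero, and the lemma follows.
\end{proof}

\begin{proposition}\label{ground}
The eigenvalue $t_j(u)$ of $\tau_j(u)$ on $\Om_N$ is even and has no zeros in $\Sigma$. With $Y_j=w_jt_{j-1}t_{j+1}$, on the real line we have
\beq\label{TBA}
\log t_j=s*\log(1+Y_j),\qquad\max(1,j-k+1)\le t_j\le j+1 .
\eeq
Moreover, $\|\tau_j(u;\phi)\|\le|t_j(u)|$ in $\Sigma$ and $H(\phi)\ge E_N$ for all real $\phi$.
\end{proposition}
\begin{proof}
{\it The maximal solution.} Consider the monotone map
$$
\Phi(t)_j=\exp\bigl(s*\log(1+w_jt_{j-1}t_{j+1})\bigr),\qquad t_0=1,
$$
on sequences of nonnegative functions. It does not increase the upper bound in~\eqref{TBA} and does not decrease the lower one. So the iterates of the upper bound decrease to an even solution of~\eqref{TBA}, which we denote by $t$. The functions $t_j$ extend holomorphically to $\Sigma$ and satisfy~\eqref{T} and $1\le|t_j|\le j+1$ there.

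Let $(\lambda_j)$ be a joint eigenvalue of $\tau_j(\,\cdot\,;\phi)$. By \eqref{poisson}, \eqref{T}, and \eqref{bound}, on $\R$ we have $|\lambda|\le\Phi(|\lambda|)$ and $|\lambda_j|\le j+1$. Hence $|\lambda_j|\le t_j$ on $\R$. By~\eqref{T}, the inequality $|\lambda_j|\le|t_j|$ holds on the boundary of $\Sigma$, and so in $\Sigma$.

For $j=k$ and $u=i/2$ both sides equal $1$. Comparing normal derivatives and using~\eqref{ham}, we see that the energy corresponding to $\lambda$ is at least that corresponding to $t$. In view of Lemma~\ref{PF}, it only remains to prove that $t$ is a joint eigenvalue for $\phi=0$.

{\it Polynomiality.} Relation~\eqref{T} extends $t_j$ holomorphically to $|\Im u|\le1$, with $|t_j|\le(j+1)^2$. Put $T_j=\varkappa_j^Nt_j$, $\Delta=q_1^N$, and
$$
D_j(u)=T_j(u)\prod_{r=1}^{j-k}\Bigl(u+i\bigl(r-\tfrac{j-k+1}2\bigr)\Bigr)^N,
$$
the product being empty for $j\le k$. Then~\eqref{T} becomes
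$$
D_j\up D_j\dn-D_{j-1}D_{j+1}=\prod_{r=1}^j\Delta\bigl(u+i(r-\tfrac{j+1}2)\bigr).
$$
Put $F_0=T_1$ and
\beq\label{rec}
F_j(u)=\frac{D_{j+1}(u)+\Delta(u+i\frac{j-1}2)D_{j-1}(u-i)}{D_j(u-i/2)},\qquad0\le\Im u\le1 .
\eeq
Two consecutive relations for $D$ show that $F_j=F_{j-1}\up$ where both sides are defined. For $j>k$, formula~\eqref{rec} reduces to
$$
F_j(u)=\frac{(u+i\frac{j-k}2)^NT_{j+1}(u)+(u+i\frac{j+k}2)^NT_{j-1}(u-i)}{T_j(u-i/2)} .
$$
Thus all $F_j$ are holomorphic and are bounded by a fixed polynomial in $|u|+j$. The rule $T_1(u+ij/2)=F_j(u)$ and complex conjugation continue $T_1$ to an entire function of polynomial growth.

By~\eqref{TBA}, it is a polynomial of degree $N$ with leading coefficient $\alpha\in[1,2]$. By~\eqref{T}, $t_j(\infty)=U_j(\alpha/2)$, where $U_j$ are the Chebyshev polynomials. These numbers are all positive, so $\alpha=2$. Note also that the polynomial $D_{k+1}$, computed from $D_0=1$ and $D_1=T_1$ by the recursion~\eqref{rec} with $F_j(u)=T_1(u+ij/2)$, is divisible by $u^N$.

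{\it Counting.} We show, in the spirit of separation of variables \cite{Skl}, that every such polynomial is an eigenvalue. Consider the commuting operators
$$
\tr\operatorname{diag}(1,b)\,\sL_1^{(1)}(u-a_1)\cdots\sL_1^{(N)}(u-a_N)=(1+b)u^N+\cdots,
$$
with small $a_n$ and arbitrary $b$. Replace $\Delta$ by $b\prod q_1(u-a_n)$. By (R3), for each joint eigenvalue the polynomial $D_{k+1}$ is divisible by $\prod(u-a_n)$. This is a system of $N$ equations of degree $k+1$ for the $N$ lower coefficients.

The system has no solutions at infinity. Indeed, such a solution would be a nonzero polynomial $p$ of degree less than $N$ with $\prod_{r=0}^kp(u+i(r-k/2))$ divisible by $\prod(u-a_n)$, and this forces $N$ zeros of $p$. So the system has $(k+1)^N$ solutions, counted with multiplicity, and they depend continuously on $(a,b)$.

For $b=0$ and distinct $a_n$, the operators are triangular, with the $(k+1)^N$ distinct eigenvalues $\prod(u-a_n+i\mu_n)$, $\mu_n\in\{-k/2,\dots,k/2\}$. Hence every solution is a joint eigenvalue for generic $(a,b)$, and then, by continuity, for $a=0$, $b=1$. The eigenvalue of $\tau_1$ determines those of all $\tau_j$ by~\eqref{T}.
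\end{proof}

In particular, $t_k(i/2)=1$, so that $\bP\Om_N=0$.

\smallskip\noindent{\bf 3. The low-energy eigenvalues.} Put
$$
\rho_j=\tau_j/t_j,\qquad\gamma_j=\frac{Y_j}{1+Y_j},\qquad u_N=\frac1\pi\log2N,\qquad\bH^\pm=\frac{\bH\pm\bP}2 .
$$
We use the same letters for the commuting operators $\rho_j,\bH,\bP$ and for their joint eigenvalues. Then $|\rho_j|\le1$ in $\Sigma$, and
\beq\label{rho}
\rho_j\up\rho_j\dn=1-\gamma_j(1-\rho_{j-1}\rho_{j+1}).
\eeq

\begin{lemma}\label{reg}
Let $u\in\R$ and $0<r\le1/4$. Let $\rho$ be a real rational function with $|\rho|\le1$ in $\Sigma$ and $1-\rho(u)\le\delta$. Assume that in the disk $|v-u|\le r$ the functions $\rho\up,\rho\dn$ are holomorphic and $|\rho\up\rho\dn-1|\le\delta$. If $\delta\le\delta_0(r)$, then $|1-\rho(v)|\le C_r\delta$ for $|\Re v-u|\le r/4$, $|\Im v|\le1/2+r/4$.
\end{lemma}
\begin{proof}
Since $\Re(1-\rho)\ge0$, Harnack's inequality gives the estimate on compact subsets of the interior of $\Sigma$. In the disk, put $F=\rho\up/\sqrt{\rho\up\rho\dn}$. The function $g=\log|F|$ is harmonic and vanishes on the real diameter. It is at most $C\delta$ in the lower half-disk, and $F(u-ir/2)=1+O(\delta)$.

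The Poisson kernel of the half-disk at $u-ir/2$ is comparable with $|\sin\alpha|$ on the arc $u+re^{i\alpha}$. So $\int|g\sin\alpha|\,d\alpha=O(\delta)$, and the $n$th coefficient of the sine series of $g$ is $O(n\delta)$. Hence $F=1+O(\delta)$ in the disk of radius $r/2$.
\end{proof}

Put $\delta_j=1-\rho_j$. The function $Y_j$ is bounded in $\Sigma$ and nonnegative on $\R$, so $|1+Y_j|\ge1/2$ in a strip around $\R$ that does not depend on $N$. Therefore~\eqref{rho}, Lemma~\ref{reg}, and Harnack's inequality give, for all joint eigenvalues,
\beq\label{harnack}
|\delta_j(v)|\le C_{j,R}\,(\delta_{j-1}+\delta_j+\delta_{j+1})(u),\qquad u\in\R,\ v\in\Sigma,\ |v-u|\le R .
\eeq
(If the sum on the right is not small, this is trivial.)

Let $\Pi_E$ be the spectral projection $\{\bH\le E,\ |\bP|\le E\}$.

\begin{lemma}\label{exp}
Fix $E$. For large $N$, the joint eigenvalues in the range of $\Pi_E$ satisfy
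\beq\label{julia}
0\le\delta_k(u)\le C\,\bH\,\frac{\cosh\pi u}N,\qquad u\in\R .
\eeq
Further, there is $\theta_E$ such that, for $\Re\theta\le\theta_E$ and $\theta\in\Sigma$,
\beq\label{window}
\rho_k(\pm(u_N+\theta))=1-4\pi e^{\pi\theta}\bH^\pm+O_E(|e^{2\pi\theta}|)+o(1).
\eeq
The term $o(1)$, as $N\to\infty$, is uniform in the eigenvalue and locally uniform in $\theta$.
\end{lemma}
\begin{proof}
In the variable $z=e^{\pi u}$, the function $\rho_k$ maps the right half-plane to the unit disk. By~\eqref{ham}, at $z=i$ it takes the value $e^{-2\pi i\bP/N}$, and its derivative has modulus $2\pi\bH/N$. For real $u$, Julia's lemma gives
$$
|e^{-2\pi i\bP/N}-\rho_k(u)|^2\le\frac{2\pi\bH}N\,\cosh\pi u\,\bigl(1-\rho_k(u)^2\bigr),
$$
which implies~\eqref{julia}.

For $|\Im v|\le1/4$ we have $|w_k(v)|\le\exp(-cN/\cosh(\pi\Re v))$. Let $a=u_N-C_E$ with a large constant $C_E$. By Lemma~\ref{reg}, the function $g=\log\rho_k$ is holomorphic and bounded for $|\Re v|\le a$, $|\Im v|\le1/2+b$, where $b=1/16$. By~\eqref{rho}, $g\up+g\dn=O(|w_k|)$.

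Apply the Cauchy formula with the kernel $\pi/\sinh\pi(v-u)$ to the rectangle $|\Re v|\le a$, $|\Im v-b|\le1/2$. Let $|\Re u|\le a-1$ and $0\le\Im u\le(1+b)/2$. The two horizontal sides contribute
$$
\int_{-a+ib}^{a+ib}s(v-u)\,(g\up+g\dn)(v)\,dv .
$$
In this integral and in those over the vertical sides, replace the kernel for $\pm\Re v>0$ by its leading term, a constant multiple of $e^{\pm\pi(u-v)}$. The error in the kernel is $O(|e^{\pm3\pi(u-v)}|)$. Both $e^{-3\pi a}$ and $\int e^{-3\pi|x|}|w_k(x+ib)|\,dx$ are $O(N^{-3})$. Therefore, with some constants $A_\pm$,
$$
g(u)=-A_+e^{\pi u}-A_-e^{-\pi u}+O_E\bigl(N^{-3}e^{3\pi|\Re u|}\bigr).
$$
By~\eqref{ham}, $g(i/2)=-2\pi i\bP/N$ and $g'(i/2)=-2\pi^2i\bH/N$. Hence $A_\pm=2\pi\bH^\pm/N+O(N^{-3})$. The case $\Im u\le0$ follows by conjugation, and $e^{\pi u_N}=2N$ gives~\eqref{window}.
\end{proof}

\smallskip\noindent{\bf 4. Separation of the two chiralities.}

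\begin{lemma}\label{tight}
The operators $J_m(x)\Pi_E$ are bounded uniformly in $N$. For $E'\ge2(E+|m|)$, we have $\|(1-\Pi_{E'})J_m(x)\Pi_E\|\le C/\sqrt{E'}$.
\end{lemma}
\begin{proof}
Let $J$ be the real or imaginary part of $J_m(x)$, and let $K=i[\bH,J]$. Since $h$ is invariant, $\|[J,[J,\bH]]\|\le C$. So, for all real $\alpha$,
$$
0\le e^{-i\alpha J}\bH e^{i\alpha J}\le\bH+\alpha K+C\alpha^2 .
$$
It follows that the compression of $K$ to $\{\bH\le2E'\}$ has norm $O(\sqrt{E'})$. Hence the block of $J$ from $\{\bH\le E\}$ to $\{E'<\bH\le2E'\}$ has norm $O(\sqrt{E'}/(E'-E))$. Summing over dyadic intervals, and using the fact that $J_m(x)$ lowers $\bP$ by $m$ modulo $N$, we get the second assertion.

It remains to bound $X=\Pi_EJ_m(x)\Pi_E$. Let $\eps=e^{\pi\theta}$ be small and positive. By~\eqref{ward} and~\eqref{window},
$$
4\pi\eps\|[\bH^\pm,X]\|\le C+(C_E\eps^2+o(1))\|X\| .
$$
Since $[\bH^+-\bH^-,X]=-mX$, this bounds $\|X\|$ for $m\ne0$. The operators $J_0$ are commutators of $J_1$ and $J_{-1}$.
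\end{proof}

Fix a free ultrafilter on the even integers. It suffices to prove Theorem~\ref{main} along it. Let $\K$ be the ultraproduct of the spaces $\X_N$, i.e., the Hilbert space of bounded sequences modulo those whose norms tend to zero along the ultrafilter. Uniformly bounded sequences of operators act in $\K$. Put $\Om=(\Om_N)$ and $\D=\bigcup_E\Pi_E\K$. The operators $\bH^\pm$ act in $\D$, and they are nonnegative by~\eqref{window}, since $\rho_k\le1$. By Lemma~\ref{tight}, $J_m(x)$ maps $\D$ to its closure.

Let $m\ne0$, and consider $X=\Pi_EJ_m(x)\Pi_E$ in $\K$. By~\eqref{ward} and~\eqref{key},
$$
[[X,\rho_j(u_N+\theta)],\rho_k(-u_N-\theta')]=0,\qquad\theta,\theta'\in\R .
$$
Let $\theta'\to-\infty$, and then, for $j=k$, let $\theta\to-\infty$. By~\eqref{window}, we obtain
\beq\label{wave}
[[\bH^-,X],\rho_j(u_N+\theta)]=0,\qquad[\bH^+,[\bH^-,X]]=0 .
\eeq
Now write $X=-m^{-1}[\bH^+,X]+m^{-1}[\bH^-,X]$. By~\eqref{wave}, the first term commutes with $\bH^-$ and lowers $\bH^+$ by $m$. The second term commutes with $\bH^+$ and raises $\bH^-$ by $m$. Since $E$ is arbitrary, $J_m(x)$ preserves $\D$, and on $\D$
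\beq\label{split}
J_m(x)=x^+_m+x^-_{-m},\qquad[\bH^\pm,x^\pm_m]=-mx^\pm_m,\qquad[\bH^\mp,x^\pm_m]=0 .
\eeq
Until the end of the proof, $x_m^\pm$ denote these operators in $\D$. The operator $x^\pm_{m,N}$ is the integral of $e^{it(\bH+m)}J_{\pm m}(x)e^{-it\bH}$ against the Fourier transform of $\chi$. So the sequence $x^\pm_{m,N}$ induces $x_m^\pm$. By~\eqref{wave}, {\it the operators $x^-_m$ commute with all $\rho_j(u_N+\theta)$.}

The loop algebra relations hold on $\D$, because their matrix elements can be written as inner products of vectors of the form $J\psi$, $\psi\in\D$. Separate them according to the bidegree. For nonzero $m,n$, we get
\beq\label{rel}
\begin{gathered}
[x^\pm_m,y^\pm_n]=[x,y]^\pm_{m+n}\quad(m+n\ne0),\qquad[x^+_m,y^-_n]=0,\\
Z_m(x,y):=[x^+_m,y^+_{-m}]=J_0([x,y])-[x^-_{-m},y^-_m].
\end{gathered}
\eeq
The second relation is obtained directly for $n\ne-m$. For $n=-m$, it follows by writing $x_m^+$ as a commutator of other modes. It remains to compute $Z_m(x,y)\Om$.

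\smallskip\noindent{\bf 5. The linearized $T$-system.} By~\eqref{TBA}, on the real line
\beq\label{gamma}
0\le\gamma_j\le\beta_j:=\frac{j(j+2)}{(j+1)^2},\qquad\gamma_j\ge\beta_{j-k}\quad(j>k).
\eeq

\begin{lemma}\label{max}
Let $a_0=0$, $0\le a_j\le\frac12\beta_j(a_{j-1}+a_{j+1})$ for $j\ge1$, and $a_j=o(j^2)$. Then all $a_j$ vanish.
\end{lemma}
\begin{proof}
The sequence $j(j+2)$ satisfies the recursion with equality. Hence $a_j/(j(j+2))$ is nondecreasing.
\end{proof}

As $N\to\infty$, we have $w_k(u_N+\theta)\to\hat w_k(\theta)=\exp(-e^{-\pi\theta})$. If $t$ and $\tilde t$ solve~\eqref{TBA} with weights $w_k\le\tilde w_k\le1$, then $t\le\tilde t$: apply Lemma~\ref{max} to $\sup(\log t_j-\log\tilde t_j)_+$. So~\eqref{TBA} with the weight $\hat w_k$ has at most one solution, and this solution is nondecreasing in $\theta$. By Montel's theorem, the solution $\hat t$ exists and $t_j(u_N+\theta)\to\hat t_j(\theta)$. Define $\hat Y_j$ and $\hat\gamma_j$ accordingly.

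The limits of $\hat t_j$ at $\pm\infty$ satisfy $t_j^2=1+t_{j-1}t_{j+1}$, except that $\hat t_k(-\infty)=1$. The bounds in~\eqref{TBA} then force
\beq\label{limits}
\hat t_j(+\infty)=j+1,\qquad
\hat t_j(-\infty)=\begin{cases}\sin\frac{(j+1)\pi}{k+2}\big/\sin\frac\pi{k+2},&j\le k,\\ j-k+1,&j\ge k.\end{cases}
\eeq
The shift by $k$ in the last line is the source of the level.

\begin{proposition}\label{wronsk}
Let $c_0=0,c_1,c_2,\dots$ be bounded functions on $\R$ such that
\beq\label{lin}
c_j=s*A_j,\qquad A_j=\hat\gamma_j(c_{j-1}+c_{j+1}).
\eeq
If $\sup|c_j|=o(j^2)$, then all $c_j$ vanish. If $c_j=j^2+O(j)$ uniformly, then
$$
I:=\pi\int e^{-\pi\theta}A_k(\theta)\,d\theta=6k .
$$
\end{proposition}
\begin{proof}
The first assertion follows from Lemma~\ref{max}. For the second one, put $B_j=(\log(1+\hat Y_j))'\ge0$ and $B_0=0$. By~\eqref{limits},
$$
b_j:=\int B_j=2\log\frac{j+1}{j-k+1}\qquad(j>k).
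$$
Differentiating~\eqref{TBA} gives $B_j=\hat\gamma_j(s*B_{j-1}+s*B_{j+1}+\delta_{jk}\pi e^{-\pi\theta})$. Multiply by $c_{j-1}+c_{j+1}$ and integrate. Since $s$ is even, the numbers
$$
W_j=\int(B_jc_{j+1}-B_{j+1}c_j)
$$
satisfy $W_0=0$ and $W_j-W_{j-1}=\delta_{jk}I$. So $I=W_j$ for all $j\ge k$.

Write $c_j=j^2+d_j$. The contribution of the main term to $W_j$ is
$$
b_j(j+1)^2-b_{j+1}j^2=6k+O(1/j).
$$
The average over $M\le j<2M$ of the contribution of $d$ is
$$
\frac1M\sum_{M\le j<2M}\int B_j(d_{j+1}-d_{j-1})+O(1/M).
$$
Since $b_j=O(1/j)$, it suffices to show that $\sup|d_{j+1}-d_{j-1}|=o(j)$.

By~\eqref{gamma}, $1-\hat\gamma_j=O(j^{-2})$, so $d_j=s*(d_{j-1}+d_{j+1})+O(1)$. Iterating this $n\le j/2$ times gives
$$
d_j=\sum_l2^{-n}\binom nl\,(2s)^{*n}*d_{j+n-2l}+O(n).
$$
The binomial distribution and its shift are at distance $O(n^{-1/2})$ in total variation. Hence $d_{j+1}-d_{j-1}=O(jn^{-1/2}+n)$, and we take $n=[j^{2/3}]$.
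\end{proof}

\smallskip\noindent{\bf 6. The response to a twist.} Solutions of~\eqref{lin} come from double insertions. Let $\tau^{y,x}_{j,n,n'}$ be the trace $\tau_j$ with $y$ and $x$ inserted after the factors $n$ and $n'$. Put
$$
\T_j^x=\frac1N\sum_n\tau^x_{j,n},\qquad\cS_j^{y,x}=\frac1{N^2}\sum_{n,n'}\tau^{y,x}_{j,n,n'},\qquad\cS_j=\sum_{a=1}^3\cS_j^{\sigma^a,\sigma^a}.
$$
Let $\sigma=\sigma^3$. Conjugation by $\exp(i\phi N^{-1}\sum_{l\le n}\sigma^{(l)})$, where the sum is over $1\le l\le n\le N$, spreads the twist uniformly along the chain. It turns $\tau_j(u;\phi)$ into
\beq\label{unif}
\tr\prod_n\bigl(\cL_j^{(n)}e^{i\phi\sigma/N}\bigr)=\tau_j+i\phi\T_j^\sigma-\tfrac12\phi^2\cS_j^{\sigma,\sigma}+\cdots .
\eeq

\begin{lemma}\label{twist}
{\rm(a)} Uniformly in $N$ and $u\in\R$, we have $\langle\Om_N,\cS_j\Om_N\rangle/t_j=j^2+O(j)$, and the component of $\cS_j\Om_N/t_j$ orthogonal to $\Om_N$ has norm $O(j^{3/2})$.

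{\rm(b)} $\T_j^x(u_N+\theta)\Om_N\to0$ as $N\to\infty$, locally uniformly in $\theta\in\Sigma$.
\end{lemma}
\begin{proof}
For small $\phi$, the ground state of the twisted Hamiltonian is analytic in $\phi$. In the gauge~\eqref{unif}, write it as $\Om_N+\phi\xi+\cdots$ with $\xi\perp\Om_N$. Then $\bP\xi=0$. Since $\Om_N$ is invariant, the eigenvalue of~\eqref{unif} has the form $t_j(1-\frac12\phi^2f_j+\cdots)$. The first two orders of the eigenvalue equation give
\beq\label{pert}
i\T_j^\sigma\Om_N=t_j\delta_j\xi,\qquad\langle\Om_N,\cS_j^{\sigma,\sigma}\Om_N\rangle/t_j=f_j+2\langle\xi,\delta_j\xi\rangle .
\eeq

(a) The same computation in the original gauge gives $j(j+2)/3=f_j+2\langle\tilde\xi,\delta_j\tilde\xi\rangle$, where $\tilde\xi$ does not depend on $j$ and $u$. Thus $f_j=j(j+2)/3+O_N(1)$.

Differentiating~\eqref{T} twice in $\phi$ gives $f_j=s*(\gamma_j(f_{j-1}+f_{j+1}))$. Put $g_j=(j-k)(j-k+2)/3$ for $j\ge k$, and $g_j=0$ for $j<k$. By~\eqref{gamma}, $g$ is a subsolution of this system. Applying Lemma~\ref{max} to $\sup(g_j-f_j)_+$, we get $f_j\ge g_j$ for every $N$. Since $\delta_j\ge0$,
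$$
\langle\Om_N,\cS_j\Om_N\rangle\ge3g_jt_j\ge j^3-O(j^2).
$$
On the other hand, $\|\sum_a\sigma^aU\sigma^a\|\le\|\sum_a\sigma^a\sigma^a\|=j(j+2)$ for every unitary $U$. So the proof of~\eqref{bound} gives $\|\cS_j\|\le j(j+1)(j+2)$. These two estimates imply~(a).

(b) We may take $x=\sigma$, and we must show that $\delta_j(u_N+\theta)\xi\to0$. We have three estimates, for real $u,v$:
\beq\label{three}
\langle\xi,\bH\xi\rangle\le C,\qquad\langle\xi,\delta_j(u)\xi\rangle\le C_j,\qquad\|\delta_j(u)\delta_l(v)\xi\|\le\frac{C_{j,l}}{|u-v|} .
\eeq
For the first one, note that in the gauge~\eqref{unif} each bond of $H(\phi)$ is a smooth function of $\phi/N$, so that $\|H''(0)\|=O(1/N)$. By Proposition~\ref{ground}, the second derivative of the lowest eigenvalue, which equals $\langle\Om_N,H''(0)\Om_N\rangle-2\langle\xi,(H-E_N)\xi\rangle$, is nonnegative. The second estimate follows from~\eqref{pert} and $f_j\ge0$. The third follows from~\eqref{pert} and~\eqref{key}.

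For $0<\eta<E$, the component of $\xi$ in $\{\eta<\bH\le E\}$ is bounded. By the third estimate and~\eqref{window}, its limit is killed by $\bH^+\bH^-=\bH^2/4$, and so it vanishes. The component in $\{\bH>E\}$ has norm $O(E^{-1/2})$. Hence there are $\eta_N\to0$ such that the component of $\xi$ in $\{\bH>\eta_N\}$ tends to zero.

Now take any sequence of joint eigenvalues with $\bH\le\eta_N$ and $\bP=0$. Pass to a subsequence along which all $\rho_j(u_N+\theta)$ converge inside $\Sigma$. By~\eqref{julia}, $\rho_k\to1$. By~\eqref{poisson} and~\eqref{rho},
$$
\log|\rho_j|\le-s*\bigl(\gamma_j(1-\rho_{j-1}\rho_{j+1})\bigr),
$$
so $|\rho_j|\to1$ implies $\rho_{j-1}\rho_{j+1}\to1$. Consequently, $\rho_j(u_N+\theta)\to\varsigma^{j-k}$ with a sign $\varsigma$ that does not depend on $j$ and $\theta$.

Split the remaining part of $\xi$ as $\xi_++\xi_-$ according to the sign of $\rho_{k+1}(u_N)$. The third estimate in~\eqref{three}, with $j=l=k+1$, $u=u_N$, $v=u_N+R$, gives $\limsup\|\xi_-\|\le C/R$ for every $R$. So $\xi_-\to0$. On the eigenvectors that enter $\xi_+$, the operator $\delta=(\delta_{j-1}+\delta_j+\delta_{j+1})(u_N)$ tends to zero uniformly. By~\eqref{harnack} and~\eqref{three},
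$$
\|\delta_j(u_N+\theta)\xi_+\|^2\le C\|\delta\xi_+\|^2=o(1)\langle\xi,\delta\xi\rangle\to0 .\qedhere
$$
\end{proof}

Let $\E$ be the space of $\psi\in\D$ such that $\bH^\pm\psi=0$ and $\rho_j(u_N)\psi=\psi$ for all $j$. By~\eqref{harnack}, then $\delta_j(u_N+\theta)\psi_N\to0$ locally uniformly in $\Sigma$. For $\psi\in\E$, put
$$
c_j(\theta)=\lim_N\ \langle\psi_N,\cS_j(u_N+\theta)\Om_N\rangle\big/t_j(u_N+\theta).
$$
Substitute~\eqref{unif} into~\eqref{T}, and take the matrix element of the coefficient of $\phi^2$ between $\psi_N$ and $\Om_N$. The terms containing $\T$ tend to zero by Lemma~\ref{twist}(b). Summing over the three directions and using~\eqref{poisson}, we see that $c$ satisfies~\eqref{lin}.

By Lemma~\ref{twist}(a) and Proposition~\ref{wronsk}, $c=0$ for $\psi\perp\Om$, and $I=6k$ for $\psi=\Om$. The function $A_k$ is holomorphic and bounded in a strip around $\R$, and it decays doubly exponentially at $-\infty$. Shifting the contour in $c_k=s*A_k$ slightly upward and expanding the kernel, we obtain
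\beq\label{ck}
c_k(\theta+i/2)=\frac{6ki}\pi\,e^{\pi\theta}\langle\psi,\Om\rangle+O(e^{2\pi\theta}),\qquad\theta\to-\infty .
\eeq

\smallskip\noindent{\bf 7. The level.}

\begin{proposition}\label{level}
For $m\ge1$, we have $Z_m(x,y)\Om=mk(x,y)\Om$.
\end{proposition}
\begin{proof}
By the last formula in~\eqref{rel}, $Z_m(x,y)$ commutes with all $\rho_j(u_N)$. So $Z_m(x,y)\Om\in\E$, and it suffices to pair this vector with $\psi\in\E$.

Let $\theta$ be real and negative, $\eps=e^{\pi\theta}$, and $u=u_N+\theta$. For an interval of sites $\Lambda$, consider the product $\MM_\Lambda=\prod_{n\in\Lambda}(\cL_k\up\cL_k\dn)^{(n)}(u)$ in the auxiliary space $V_k\otimes V_k$. The operator $\hat x=x\otimes1+1\otimes x$ kills the invariant line. Hence, by (R3) and~\eqref{bound},
\beq\label{local}
\|\MM_\Lambda\|\le C,\qquad\|\hat x\,\MM_\Lambda\|\le C\tanh^{|\Lambda|}(\pi u/2)\le Ce^{-|\Lambda|/(N\eps)} .
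\eeq
Put
$$
Q(y)=\tr(y\otimes1)\MM_{[1,N]}=(\tau^y_{k,0})\up\,\tau_k\dn,\qquad G_n=\tr(y\otimes1)\MM_{[1,n]}\,\hat x\,\MM_{[n+1,N]} .
$$
By invariance, $[x^{(n)},Q(y)]=G_n-G_{n-1}$. Also, $G_N=G_0+Q([x,y])$. Summation by parts gives
$$
[J_m(x),Q(y)]=Q([x,y])+(1-e^{2\pi im/N})\sum_{n=0}^{N-1}e^{2\pi imn/N}G_n .
$$
By~\eqref{local}, $\|G_n\|\le Ce^{-(N-n)/(N\eps)}$. Therefore, in norm,
\beq\label{star}
[J_m(x),Q(y)]=Q([x,y])-\frac{2\pi im}N\sum_{n=0}^{N-1}G_n+O(\eps^2)+o(1).
\eeq
Take the matrix element of~\eqref{star} between $\psi_N$ and $\Om_N$. We may assume that $\bP\psi_N=0$.

{\it The right-hand side.} By translation invariance, we may average over the position of $y$. The term $Q([x,y])$ tends to zero by Lemma~\ref{twist}(b). So does the part of $N^{-1}\sum G_n$ that comes from $1\otimes x$, since it equals $(\tau^y_{k,0})\up(\T_k^x)\dn$. As $t_k\up t_k\dn=1+O(\eps^2)$, what remains is
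$$
-2\pi im\,\langle\psi_N,\cS_k^{y,x}(u+i/2)\Om_N\rangle\big/t_k(u+i/2)+O(\eps^2).
$$

{\it The left-hand side.} It involves only the matrix elements of $Q(y)$ that raise $\bP$ by $m$, between vectors of $\D$. By~\eqref{ward} and translation invariance, in the limit they coincide with those of $(2\pi im)^{-1}[J_{-m}(y),\tau_k\up]\,\tau_k\dn$. By~\eqref{window}, $\rho_k\up(u)=1-4\pi i\eps\bH^++O(\eps^2)$. So this operator equals $2\eps y^+_{-m}+O(\eps^2)$, and the left-hand side is $2\eps\langle\psi,Z_m(x,y)\Om\rangle+O(\eps^2)$.

Comparing the two sides, we get
\beq\label{Z}
\frac1m\langle\psi,Z_m(x,y)\Om\rangle=-\frac{\pi i}\eps\,\frac{\langle\psi_N,\cS_k^{y,x}(u+i/2)\Om_N\rangle}{t_k(u+i/2)}+O(\eps)+o(1),
\eeq
where $o(1)$ is locally uniform in $\theta$. The main term does not depend on $m$. Hence $Z_m(x,y)\Om=m\,\zeta(x,y)$ for a bilinear map $\zeta$ with values in $\E$. By the Jacobi identity,
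$$
Z_{m+n}([x,y],z)=Z_m(x,[y,z])-Z_n(y,[x,z]),\qquad m,n\ge1,
$$
and so $\zeta([x,y],z)=\zeta(x,[y,z])$. Thus $\zeta(x,y)=(x,y)\zeta_0$ with $\zeta_0\in\E$.

Finally, sum~\eqref{Z} over $x=y=\sigma^a$, and average over $\theta$ in an interval of length one. This allows us to pass to the limit on the boundary of $\Sigma$, since the boundary values of uniformly bounded convergent holomorphic functions converge weakly. Moving the interval to $-\infty$ and using~\eqref{ck}, we get $6\langle\psi,\zeta_0\rangle=6k\langle\psi,\Om\rangle$. So $\zeta_0=k\Om$.
\end{proof}

Let $\V'\subset\D$ be the space generated from $\Om$ by the nonzero modes. For $m\ge1$, the operator $Z_m(x,y)-mk(x,y)$ kills $\Om$ and commutes with all $z_n^-$. Its commutator with $z_n^+$ is $[[x,y],z]^+_n$. For $n\ne\pm m$ this is the Jacobi identity, and these modes generate the others. Hence the restriction of this operator to $\V'$ depends only on $[x,y]$, and it does so linearly. Denote it by $[x,y]_0^+$, and put $x_0^-=J_0(x)-x_0^+$.

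By~\eqref{rel}, we obtain two commuting unitary actions of $\gh$ of level $k$ on $\V'$. The zero modes kill $\Om$. The positive modes kill $\Om$ because $\bH^\pm\ge0$. A unitary highest weight module is irreducible, so $\V'$ is unitarily isomorphic to $\V$. By~\eqref{split}, $\bH^\pm$ corresponds to $L_0^\pm$. The sequence $(\Theta_Nv)$ represents the vector of $\V'$ that corresponds to $v$. This gives all the assertions of Theorem~\ref{main} along the chosen ultrafilter. The ultrafilter was arbitrary, so the proof is complete.

\section{The limit in more detail}\label{sec:more}

\subsection{The central charge}

The Sugawara construction gives a Virasoro algebra of central charge $3k/(k+2)$ in $L_{0,k}$. Proposition~\ref{ground} justifies the dilogarithm computation of \cite{KP}, which finds the same number in the ground state energy.

\begin{theorem}\label{casimir}
As $N\to\infty$,
$$
E_N=Ne_k-\frac{\pi^2}{12N}\cdot\frac{3k}{k+2}+o(1/N).
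$$
\end{theorem}
\begin{proof}
By~\eqref{ham}, \eqref{TBA}, and dominated convergence,
$$
N(E_N-Ne_k)=-\frac{\pi N}4\int\frac{\cosh\pi u}{\sinh^2\pi u}\log(1+Y_k)\,du\ \to\ -\frac\pi2\int e^{-\pi\theta}g_k\,d\theta ,
$$
where now $g_j=\log(1+\hat Y_j)$ and $g_0=0$. Put $\ell_j=\log\hat Y_j=s*(g_{j-1}+g_{j+1})-\delta_{jk}e^{-\pi\theta}$. Since $s$ is even,
$$
\sum_{j\le M}\int(\ell_j'g_j-\ell_jg_j')=2\pi\int e^{-\pi\theta}g_k+\int\bigl(g_M\,s*g'_{M+1}-g_M'\,s*g_{M+1}\bigr).
$$
The last integral is $O(M^{-1}\log M)$. The $j$th term on the left equals $2{\cal R}(\hat t_j(-\infty)^{-2})-2{\cal R}(\hat t_j(+\infty)^{-2})$, where $\cal R$ is the Rogers dilogarithm. By~\eqref{limits}, the sum telescopes as $M\to\infty$, and
$$
\pi\int e^{-\pi\theta}g_k=\sum_{j=1}^k{\cal R}\left(\frac{\sin^2\frac\pi{k+2}}{\sin^2\frac{(j+1)\pi}{k+2}}\right)=\frac{\pi^2}6\cdot\frac{3k}{k+2} .
$$
The last equality is the Kirillov--Reshetikhin identity, see \cite{Kir}.
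\end{proof}

\subsection{The loop group and the Virasoro algebra}

Theorem~\ref{main} has a consequence that involves no energy filter. Let $f(\alpha)=\sum f_me^{im\alpha}$ be a trigonometric polynomial with values in $\mathfrak{su}_2$. Put
$$
U_N(f)=\bigotimes_{n=1}^Ne^{f(2\pi n/N)},\qquad U(f)=\exp\sum_m\bigl((f_m)^+_m+(f_m)^-_{-m}\bigr).
$$
The last sum is essentially skew-adjoint on $\V$, see \cite{GW}. Let $d=L_0^++L_0^-$.

\begin{corollary}
For all such $f^{(1)},\dots,f^{(r)}$ and all real $t_1,\dots,t_r$,
$$
\Bigl\langle\Om_N,\prod_{l=1}^re^{it_l\bH}U_N(f^{(l)})\,\Om_N\Bigr\rangle\to\Bigl\langle\Om,\prod_{l=1}^re^{it_ld}\,U(f^{(l)})\,\Om\Bigr\rangle .
$$
\end{corollary}
\begin{proof}
Let $A_N$ be one of the self-adjoint generators on the left, and let $A$ be the corresponding generator on the right. The resolvents $(A_N\pm i)^{-1}$ act in $\K$. By Theorem~\ref{main}, they send $(A\pm i)v$ to $v$ for $v\in\V'$. So they coincide with $(A\pm i)^{-1}$ on the closure of $\V'$. The same then holds for all bounded continuous functions of $A_N$.
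\end{proof}

On a finite-dimensional subspace of $\V$, each Sugawara operator $L_n^\pm$ agrees with an $\g$-invariant polynomial in the nonzero modes. The same polynomial in the operators $x^\pm_{m,N}$ commutes with $\g$. By Schur--Weyl duality, it comes from the group algebra of the symmetric group ${\mathfrak S}_{kN}$, which acts in $V_1^{\otimes kN}\supset\X_N$. Thus we obtain the following link between the symmetric groups and the Virasoro algebra, of the kind sought in \cite{SW,TV}.

\begin{corollary}
For every $n$, there are elements $L^\pm_{n,N}\in\C[{\mathfrak S}_{kN}]$ that preserve $\X_N$ and satisfy $\|L^\pm_{n,N}\Theta_Nv-\Theta_NL_n^\pm v\|\to0$ for all $v\in\V$. Here $L_n^\pm$ are two commuting Virasoro algebras of central charge $3k/(k+2)$.
\end{corollary}
\begin{proof}
Take the above polynomials for the subspaces $\{d\le M\}$, and let $M$ tend to infinity sufficiently slowly with $N$.
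\end{proof}

\subsection{Examples}

Theorem~\ref{main} gives the limit of the static structure factor:
$$
\Bigl\|\sum_ne^{2\pi imn/N}(S^3)^{(n)}\,\Om_N\Bigr\|^2\to\frac{k|m|}2 .
$$
In the limit, all of its spectral weight lies at the energy $\pi^2|m|/N$. The constants of Theorem~\ref{casimir} for small $k$ are as follows.

\begin{center}
\begin{tabular}{|c|c|c|c|c|}
\hline
$k$&1&2&3&4\\
\hline
$e_k$&$1-\log2$&$1/2$&$4/3-\log2$&$3/4$\\
\hline
$3k/(k+2)$&$1$&$3/2$&$9/5$&$2$\\
\hline
\end{tabular}
\end{center}

For $k=1$, the operator $2(N-H)$ is the Coxeter--Laplace operator of \cite{SW}, and its largest eigenvalue is $2N\log2+\pi^2/(6N)+o(1/N)$. For $k=2$, we have $h=\frac32+\frac14(X-X^2)$ with $X=\sum_aS^a\otimes S^a$. So the spin one chain $\sum_n(X_{n,n+1}-X_{n,n+1}^2)$ has ground state energy $-4N-\pi^2/(2N)+o(1/N)$, and its spin density generates two copies of $\gh$ of level $2$.

\end{document}
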